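\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cl}{Cl}
\numberwithin{equation}{subsection}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\rd}[1]{\left\lfloor{#1}\right\rfloor}

\title[Complements on semi-log canonical pairs]{Complements on Semi-Log Canonical Pairs with Arbitrary Coefficients}
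\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound complements on connected projective semi-log canonical pairs with arbitrary real coefficients. The bound depends on the coregularity, but not on the dimension, the number of components or the coefficients. The only obstruction is one already visible on the projective line, and we determine the coefficient sets for which it can be avoided. In coregularity zero there is a $2$-complement whenever no coefficient equals $1/3$.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

We work over $\C$. Our aim is to remove the restrictions on dimension, normality and coefficients from the following statement, which Xu formulated and proved for $d\le 3$ \cite{Xu}. Here $\Phi(\mathfrak R)=\{1-r/m\mid r\in\mathfrak R,\ m\in\N\}$.

\begin{conj}\label{conj}
Fix $d\in\N$ and a finite set $\mathfrak R\subset[0,1]\cap\Q$. For some $n=n(d,\mathfrak R)$, every projective lc pair $(X,B)$ of dimension $d$ with $B\in\Phi(\mathfrak R)$ and $-(K_X+B)$ ample has an $n$-complement $B^+\ge B$.
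\end{conj}

Let $X$ be projective and demi-normal, and let $B$ be a boundary with real coefficients. An \emph{$\R$-complement} of $(X,B)$ is a boundary $\Theta\ge B$ with $(X,\Theta)$ slc and $K_X+\Theta\sim_\R0$. One exists if $(X,B)$ is slc and $-(K_X+B)$ is semiample. The \emph{coregularity} of $\Theta$ is the least dimension of a stratum on a dlt model of the normalisation of $(X,\Theta)$. It is at most $\dim X$.

We call a boundary $B^+$ a \emph{weak $n$-complement} of $(X,B)$ if $(X,B^+)$ is slc, $n(K_X+B^+)\sim0$, and the coefficients $b,b^+$ of each prime divisor in $B,B^+$ satisfy
\[
nb^+\ge (n+1)b-1 .
\]
It is an \emph{$n$-complement} in the usual sense exactly when this inequality is strict for all $b<1$. The two notions can differ only at coefficients $b\in(0,1)\cap\frac1{n+1}\Z$.

Write $\|x\|$ for the distance from $x$ to $\Z$. A set $\cG\subset\N$ is \emph{recurrent} (in the sense of Bohr) if for all $x_1,\dots,x_k\in\R$ and $\delta>0$, some $n\in\cG$ has $\|nx_i\|<\delta$ for all $i$. By Dirichlet's theorem, the multiples of a fixed number form a recurrent set. Our main result is the following.

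\begin{thm}\label{main}
Let $c\ge0$ be an integer and $\cG$ a recurrent set. There is a finite set $\cN\subset\cG$, depending only on $c$ and $\cG$, with the following property. Suppose that
\begin{itemize}
\item $X$ is connected, projective and demi-normal, of any dimension,
\item $B$ is a boundary with arbitrary real coefficients, and
\item $(X,B)$ has an $\R$-complement of coregularity at most $c$.
\end{itemize}
Then $(X,B)$ has a weak $n$-complement for some $n\in\cN$. It can be taken to be an $n$-complement, unless $1$ is a sum (with repetitions allowed) of coefficients of $B$ lying in $(0,1)\cap\frac1{n+1}\Z$.
\end{thm}

The exception has a simple origin. If $b_1+\dots+b_l=1$ is such a sum, then $(\PP^1,\infty+\sum b_jp_j)$ has no $n$-complement.

\begin{cor}\label{hyper}
Conjecture \ref{conj} holds in every dimension. Its conclusion holds for every connected projective slc pair with $B\in\Phi(\mathfrak R)$ that has an $\R$-complement of coregularity at most $c$, with $n$ depending only on $c$ and $\mathfrak R$.
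\end{cor}

In coregularity zero the answer is explicit.

\begin{thm}\label{zero}
If $c=0$, the conclusion of Theorem \ref{main} holds for every even $n$. In particular, $(X,B)$ has a $2$-complement if no coefficient of $B$ equals $1/3$.
\end{thm}

Theorem \ref{main} also gives the exact range of coefficients for which ordinary complements are bounded. For $\Lambda\subset(0,1)\cap\Q$, let $\cG(\Lambda)$ be the set of $n$ such that $1$ is not a sum of elements of $\Lambda\cap\frac1{n+1}\Z$.

\begin{thm}\label{class}
Consider boundaries whose rational coefficients lie in $\Lambda\cup\{0,1\}$, the irrational ones being arbitrary. The following are equivalent.
\begin{enumerate}
\item $\cG(\Lambda)$ is recurrent.
\item For each $c$, the pairs of Theorem \ref{main} with such a boundary have $n$-complements with $n$ bounded.
\item For each $d$, the projective lc log Fano pairs of dimension $d$ with such a boundary have $n$-complements with $n$ bounded.
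\end{enumerate}
\end{thm}

These conditions hold if $\Lambda$ satisfies the DCC. They hold for $\Lambda=[\delta,1)\cap\Q$ if and only if $\delta\ge1/2$.

\subsection*{Earlier work}
Birkar bounded complements on Fano type varieties with hyperstandard coefficients \cite{Bir19}. Still for Fano type varieties, Shokurov treated arbitrary coefficients when there is a klt $\R$-complement or the rational coefficients satisfy the DCC. He also showed that some hypothesis is needed from dimension three on \cite{Sho}; see also \cite{CHHX}. Xu's theorem was extended to other normal threefolds in \cite{FMX,CHX}. Bounds in terms of coregularity go back to \cite{FMM,FFMP}.

Boundedness for lc pairs is the subject of the recent preprint \cite{Liu}, which we know only through its citation in \cite{HLS}. We claim no priority for Conjecture \ref{conj} itself. The point here is that the pair may have any number of components, any dimension and any real coefficients at once. Shokurov singles out the non-normal case as a challenge in the introduction to \cite{Sho}.

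\subsection*{Method and inputs}
A boundary with arbitrary coefficients has to be rounded, and roundings made on different components need not agree along the conductor. We therefore round all log discrepancies in $[0,1]$, on all models at once. This gives a graded ring that is birationally invariant and compatible with adjunction. We then show that an invariant complement on a minimal stratum extends to the whole pair \emph{with the same index} (Theorem \ref{ext}).

The induction over strata is modelled on Fujino's admissible sections \cite{Fuj00}, as used in \cite{Xu}. Running an MMP on the difference between a complement and the boundary is taken from \cite{FMX}. Section \ref{sec-ft} follows the strategy of \cite{Sho,CHHX}.

We use the good minimal model theorem and the index theorems of 2026, which are at present preprints. They are stated as Theorems \ref{gmm} and \ref{index}. Theorem \ref{zero} needs only the first. We treat only projective pairs, and for $c>0$ our bounds are not explicit.

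\section{\bf Preliminaries}

We follow \cite{Kol} for pairs and slc pairs, and \cite{BZ,Bir19} for generalised pairs. A divisor over a variety is always prime, and $a(E,X,B)$ is its log discrepancy. A \emph{stratum} of an irreducible lc pair is the variety itself or an lc centre.

\subsection{Calabi--Yau pairs and forms}\label{forms}
A \emph{CY pair} is an irreducible projective lc pair $(Z,\Theta)$ with rational coefficients and $K_Z+\Theta\sim_\Q0$. We write $a(E)=a(E,Z,\Theta)$. We write $\Bir(Z,\Theta)$ for the group of crepant birational (B-birational) self-maps.

An \emph{$m$-form} on $Z$ is a nonzero rational section $s$ of $\omega_Z^{-m}$. This is a birational notion. We put
\[
a_s(E)=1-\tfrac1m\ord_E(s)\in\tfrac1m\Z ,
\]
the log discrepancy of $E$ for the sub-pair $(Z,\frac1m\dv s)$. The boundary $\Theta$ itself equals $\frac1m\dv s$ for some $m$ and $s$.

If $m$ is even and $a_s(Y)\le0$, the Poincar\'e residue gives a restriction $s|_Y$. It is zero exactly when $a_s(Y)<0$. Iterated restrictions do not depend on the order, as $m$ is even.

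An lc place $Y$ of a CY pair is a boundary component on some dlt model. By adjunction it is a CY pair, well defined up to crepant birational equivalence. Suppose that $(Z,\Theta)$ is dlt and that the centre $C$ of $Y$ has codimension $k+1$. Then $Y$ is monomial along $C$, so it is crepant birational over $C$ to $(C,\Theta_C)\times(\PP^1,0+\infty)^k$. If $s$ is a regular section of $-m(K_Z+\Theta)$ at the generic point of $C$, then
\begin{equation}\label{toric}
s|_Y=s|_C\otimes(t_1\partial_{t_1}\wedge\dots\wedge t_k\partial_{t_k})^m .
\end{equation}

\subsection{Minimal strata}\label{facts}
Let $f\colon Z\to T$ be a contraction, and let $(Z,B)$ be dlt with rational coefficients and $K_Z+B\sim_\Q0/T$. We use three known facts.

(F1) Let $(Z',B')$ be another such pair, crepant birational to $(Z,B)$ over $T$. Let $W\subset Z$ and $W'\subset Z'$ be minimal strata mapping to the same closed point $o\in T$. Then there is a crepant birational map $W\dashrightarrow W'$. It can be chosen to identify the residues of a given generator of $m(K_Z+B)$ over a neighbourhood of $o$, for $m$ even. See \cite[4.40, 4.45]{Kol}, \cite{KolS} and \cite[Lemma 2.16]{FG}. In particular, a CY pair has a well defined \emph{source}: the crepant birational class of a minimal stratum on a dlt model. The source is klt.

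(F2) The non-klt locus of the geometric generic fibre of $f$ has at most two connected components. If it has two, then $(Z,B)$ is crepant birational over $T$ to a conic bundle $Z'\to Q$ on whose generic fibre the boundary is reduced of degree two. The components of this bisection are then the only lc places dominating $T$. See \cite[4.37]{Kol} and \cite[Proposition 2.1]{Fuj00}. By the residue theorem on $\PP^1$, the involution of the bisection over $Q$ preserves the restriction of any $m$-form, $m$ even, whose divisor on the generic conic is $m$ times the boundary.

(F3) Suppose that $T$ is projective and $-(K_Z+B)\sim_\Q f^*H$ with $H$ ample. Then the image of a minimal stratum is contained in the image of every stratum. See \cite[Theorem 6.6]{Amb03} and \cite[4.42]{Kol}.

\subsection{Minimal models and indices}
The next two theorems are due to OpenAI. We quote them in the forms proved in \cite{HJL,HLS}.

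\begin{thm}[{\cite[Theorem 11.1]{OA1}, \cite[Theorem 1.1]{HJL}}]\label{gmm}
An lc pair $(X,B)$, projective over a quasi-projective variety $T$ and with $K_X+B$ pseudo-effective over $T$, has a good minimal model over $T$.
\end{thm}

For a $\Q$-factorial dlt pair, an MMP with scaling of an ample divisor then ends with such a model \cite[Theorem 1.9]{Bir12}.

\begin{thm}[{\cite{OA2,OA3}, \cite[Corollary 1.5, Theorem 1.6]{HLS}}]\label{index}
Fix $c$ and $m$. There is an integer $\ell=\ell(c,m)>0$ such that the following hold for klt pairs $(W,B)$ of dimension at most $c$.
\begin{enumerate}
\item If $W$ is projective, $B=0$ and $K_W\sim_\Q0$, then $\ell K_W\sim0$.
\item If $W$ is projective and $m(K_W+B)\sim0$, then $\Bir(W,B)$ acts on $H^0(m(K_W+B))$ by $\ell$-th roots of unity.
\item If $f\colon W\to T$ is a contraction and $K_W+B+\frac1m\dv\psi=f^*D$ for a rational function $\psi$, then $\ell$ times the moduli b-divisor defined by $D$ is b-Cartier.
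\end{enumerate}
\end{thm}

\section{\bf Adjunction and Rounding}

\subsection{Sets of log discrepancies}
Fix an even $n$. For $\Lambda\subset(0,1)\cap\frac1{n+1}\Z$, let $\langle\Lambda\rangle$ be the additive monoid it generates, including $0$. Put
\[
A(\Lambda)=\Big\{\frac{1-i/n-\sigma}{r}\ \Big|\ i\in\Z_{\ge0},\ \sigma\in\langle\Lambda\rangle,\ r\in\N\Big\}\cap[0,1],
\qquad A=A\big(\{\tfrac1{n+1}\}\big).
\]
Then $\{0,1\}\subset A(\Lambda)\subset A$, and $A$ accumulates only at $0$. These are variants of the hyperstandard sets of \cite{Sho}.

\begin{lem}\label{arith}
\begin{enumerate}
\item If $x\in A$, $y\in\frac1n\Z$ and $ny<(n+1)x$, then $y\le x$.
\item Let $b_1,\dots,b_l>0$ satisfy $1-b_j\in A(\Lambda)$ and $\sum b_j\le1$. Then $(1-\sum b_j)/m\in A(\Lambda)$ for all $m\in\N$.
\item If moreover $\sum b_j\in\frac1n\Z$ and $1\notin\langle\Lambda\rangle$, then every $b_j$ lies in $\frac1n\Z$.
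\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $rx=1-\frac in-\frac j{n+1}$. The integer $rny$ is less than $n+1-i-j$. Hence $rny\le n-i-j\le rnx$.

(2), (3) Write $1-b_j=(1-\tau_j)/r_j$ with $\tau_j=i_j/n+\sigma_j$. If two of the $r_j$ exceed $1$, then $l=2$ and $b_1=b_2=\frac12$, and both claims are clear. Otherwise we may assume that $r_j=1$ for $j\ge2$. Then
\[
r_1\Big(1-\sum b_j\Big)=1-\tau_1-r_1\sum_{j\ge2}\tau_j ,
\]
which gives (2). In (3), the element $\sigma_1+r_1\sum_{j\ge2}\sigma_j$ of $\langle\Lambda\rangle$ is at most $1$ and lies in $\frac1n\Z\cap\frac1{n+1}\Z=\Z$. So it is $0$. Thus $b_j\in\frac1n\Z$ for $j\ge2$, and then also for $j=1$.
\end{proof}

\subsection{Divisorial adjunction}
Let $(Z,B)$ be $\Q$-factorial dlt, $Y$ a component of $\rd B$, and $E\subset Y$ a prime divisor. Recall that
\begin{equation}\label{diff}
a(E,Y,B_Y)=\Big(1-\sum b_j\Big)\Big/m
\end{equation}
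for some $m\in\N$. Here the $b_j$ are the coefficients of the components of $B-Y$ containing $E$, each listed at least once.

\begin{defn}
A \emph{rounding} is a map $\rho$ from $[0,1]\cap\Q$ to itself with $\rho(0)=0$ and $\rho(x)\ge x$. For a CY pair $(Z,\Theta)$, let $R_m(Z)$ be the vector space consisting of $0$ and the $m$-forms $s$ such that
\[
a_s(E)\le\rho(a(E))\quad\text{for every divisor $E$ over $Z$ with } a(E)\le1 .
\]
\end{defn}

The ring $\bigoplus R_m(Z)$ depends only on $\rho$ and the crepant birational class. It is defined by infinitely many conditions, but it has a good model.

\begin{lem}\label{model}
After replacing $(Z,\Theta)$ by a crepant birational $\Q$-factorial dlt pair, the following hold. Let $B$ be the boundary with coefficient $1-\rho(a(D))$ along each prime divisor $D\subset Z$.
\begin{enumerate}
\item There are a contraction $f\colon Z\to T$ and an effective ample $\Q$-divisor $H$ with $\Theta=B+f^*H$. (If $T$ is a point, $H=0$.)
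\item An $m$-form $s$ lies in $R_m(Z)$ if and only if $\dv s\ge mB$.
\item The function $E\mapsto\ord_Ef^*H$ is $\Bir(Z,\Theta)$-invariant, and vanishes when $a(E)=1$.
\item $\Bir(Z,\Theta)$ acts on each $R_m(Z)$, and on $T$, through a finite group.
\end{enumerate}
\end{lem}

\begin{proof}
Take a log resolution $\bar Z$ with an snc divisor $\Gamma=\sum\Gamma_i$ containing the exceptional locus and the transform of $\Theta$. Let $s$ satisfy the conditions for the prime divisors of $Z$ and for the $\Gamma_i$ with $a(\Gamma_i)=0$. The part $F$ of $\dv_{\bar Z}s$ outside $\Gamma$ is then effective. For a divisor $E$, put $v_i=\ord_E\Gamma_i$ and $k=a(E,\bar Z,\Gamma)\in\Z_{\ge0}$. We have
\[
a(E)=k+\sum v_ia(\Gamma_i),\qquad a_s(E)=k+\sum v_ia_s(\Gamma_i)-\tfrac1m\ord_EF .
\]
Suppose that $a(E)\le1$. If $k\ge1$, then $k=a(E)=1$, and $v_i=0$ unless $a(\Gamma_i)=0$. So the condition $a_s(E)\le1$ holds automatically.

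If $k=0$, then $E$ is monomial along a stratum of $\Gamma$. There are finitely many choices for the stratum and for the weights $v_i$ with $a(\Gamma_i)>0$. Raising the other weights preserves $a(E)$ and does not raise $a_s(E)$. By Dickson's lemma, the conditions for a finite set of these $E$, independent of $s$, imply all the others.

Pass to a $\Q$-factorial dlt model containing this finite set and the $\Gamma_i$ with $a(\Gamma_i)=0$ \cite[1.38]{Kol}. Then (2) holds. The divisor $\Theta-B$ is effective and supported in the fractional part of $\Theta$. Hence $(Z,\Theta+\epsilon(\Theta-B))$ is dlt for small rational $\epsilon>0$. Its MMP is an MMP on $\Theta-B\sim_\Q-(K_Z+B)$. It is crepant for $\Theta$, preserves (2), and ends with (1) by Theorem \ref{gmm}.

For divisible $m$ the system $|-m(K_Z+B)|$ is free. Therefore
\[
\ord_Ef^*H=\max_{0\neq s\in R_m(Z)}a_s(E)-a(E),
\]
which gives (3). It follows that $\Bir(Z,\Theta)\subset\Bir(Z,\Theta+\epsilon f^*H)$. Both pairs have finite log pluricanonical representations \cite[Theorem 1.1]{FG}. So the action on $R_m(Z)$ is finite for divisible $m$, and so is the action on $T$. An element acting trivially on $R_{km}(Z)$ acts on $R_m(Z)$ by a scalar $k$-th root of unity. This gives (4) for all $m$.
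\end{proof}

\section{\bf Extending Complements from the Source}

\begin{defn}
Let $(W,\Theta_W)$ be a klt CY pair and $n$ an even number. An $n$-form $s$ on $W$ is \emph{admissible} if
\begin{itemize}
\item $s$ is invariant under $\Bir(W,\Theta_W)$,
\item $a_s(E)\ge0$ for all $E$, and
\item $na_s(E)<(n+1)a(E)$ whenever $a(E)\le1$.
\end{itemize}
\end{defn}

Let $\Lambda\subset(0,1)\cap\frac1{n+1}\Z$ satisfy $1\notin\langle\Lambda\rangle$; the empty set is allowed. In this section we use the rounding
\begin{equation}\label{rho}
\rho(x)=\begin{cases}x&\text{if }x\in A(\Lambda),\\ \min\{y\in A\mid y>x\}&\text{otherwise.}\end{cases}
\end{equation}

\begin{thm}\label{ext}
Suppose that $W$ carries an admissible $n$-form $s_W$. Then one can assign an $n$-form $s_Z\in R_n(Z)$ to every CY pair $(Z,\Theta)$ with source $W$, in such a way that
\begin{enumerate}
\item every crepant birational map $Z\dashrightarrow Z'$ takes $s_Z$ to $s_{Z'}$,
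\item $s_Z|_Y=s_Y$ for every lc place $Y$ of $(Z,\Theta)$, and
\item $a_{s_Z}(E)\ge0$ for all $E$.
\end{enumerate}
\end{thm}

\begin{proof}
We use induction on $\dim Z$. By Lemma \ref{arith}(1) we have $s_W\in R_n(W)$, which settles the klt pairs. Suppose that $(Z,\Theta)$ is not klt. It suffices to construct an invariant $s_Z$ satisfying (2) and (3) on one member of each crepant birational class. We take $Z$, $B$, $f\colon Z\to T$ and $H$ as in Lemma \ref{model}. ``Horizontal'' will mean dominating $T$.

\medskip
\emph{Step 1: the section on the boundary.}
Let $Y$ be a component of $\rd B=\rd\Theta$ and $E\subset Y$ a prime divisor. We claim that $\rho(a(E))\le a(E,Y,B_Y)$. We use \eqref{diff} and Lemma \ref{arith}(2).

If $E\not\subset\Supp f^*H$, no divisor through $E$ has been rounded. So $a(E,Y,B_Y)=a(E)\in A(\Lambda)$. If $E\subset\Supp f^*H$, then $a(E,Y,B_Y)$ is an element of $A$ greater than $a(E)$. The claim follows in both cases. As $s_Y\in R_n(Y)$, we get
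\[
\dv s_Y\ge nB_Y .
\]
By induction, $s_Y$ restricts to $s_C$ on every stratum $C\subset Y$. Hence $\dv s_C\ge nB_C$ too.

Let $\bar Z\to Z$ be a log resolution that is an isomorphism at the generic points of the strata, and let $\pi\colon\bar Z\to T$ be the induced map. Write the pullback of $K_Z+B$ as $K_{\bar Z}+S+\Delta$. Here $S$ is the transform of $\rd B$, and the coefficients of $\Delta$ are less than $1$. Put
\[
L=-n(K_{\bar Z}+S)-\rd{(n+1)\Delta}.
\]
For $\delta<1$ we have $\lceil n\delta\rceil\ge\rd{(n+1)\delta}$. So each $s_Y$ is a section of $L$ on the corresponding component of $S$. These sections agree on the double locus, and glue to $s_S\in H^0(S,L|_S)$.

If $C$ is a horizontal proper stratum, the effective divisor $\dv s_C-nB_C$ is $\Q$-linearly trivial over $T$. Thus $\dv s_C=n\Theta_C$ over the generic point of $T$. With the description of lc places in \ref{forms}, this gives:
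\begin{equation}\label{int}
\text{every horizontal divisor $E$ over an lc place has $a(E)\in\tfrac1n\Z$.}
\end{equation}

In Steps 2 and 3 we assume that $S$ has a horizontal component, and we work over the generic point of $T$. There $\Theta=B$, so every coefficient $\theta$ of $\Theta$ satisfies $1-\theta\in A(\Lambda)$.

\medskip
\emph{Step 2: $n\Theta$ is integral on the generic fibre.}
Compare the arguments of \cite{FMM,FFMP}. Let $D$ be a horizontal component with coefficient $\theta\in(0,1)$. An MMP on $K_Z+\Theta-\epsilon D$ over $T$ ends with a Mori fibre space $Z'\to Q$ on which $D'$ is relatively ample.

Suppose that $D'$ meets the non-klt locus of $(Z',\Theta')$. Take a $\Q$-factorial dlt model of this pair. Its exceptional locus is a divisor, since $Z'$ is $\Q$-factorial. So the transform of $D$ meets a boundary component of coefficient one along a horizontal divisor. By \eqref{diff} and \eqref{int}, $\theta$ occurs in a sum $\sum b_j\le1$ of coefficients which lies in $\frac1n\Z$.

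Otherwise, the non-klt locus is that of the dlt pair $(Z',\Theta'-\epsilon D')$, namely $\rd{\Theta'}$. It is nonempty and disjoint from $D'$, hence finite over $Q$. So the general fibre of $Z'\to Q$ is $\PP^1$, and it meets $\rd{\Theta'}$ in one point. The other coefficients on this fibre add up to $1$, and $\theta$ is among them.

In both cases Lemma \ref{arith}(3) gives $\theta\in\frac1n\Z$.

\medskip
\emph{Step 3: $s_S$ extends to the generic fibre.}
Let $k$ be the order of the Weil divisor class $n(K_Z+\Theta)$ on the generic fibre. Let $u$ be a $kn$-form with divisor $kn\Theta$ there. Then $\lambda=u|_S/s_S^k$ is a unit on the generic fibre of $S$. We look for an $n$-form $s$ with divisor $n\Theta$ on the generic fibre and $s|_S=s_S$ there. Such an $s$ is a section of $L$ on the generic fibre.

Suppose first that the geometric generic fibre of $S$ is disconnected, and take $Z'\to Q$ from (F2). The involution of the bisection preserves the restriction of a form defining $\Theta$, so it is crepant for the CY pairs concerned. By (1) it preserves $s_S$, which therefore comes from an $n$-form $s_Q$ on $Q$. Put $s=s_Q\otimes(t\partial_t)^n$, where $t$ is a coordinate on the geometric generic conic with zero and pole on the bisection. As $n$ is even, $s$ is well defined, and $s|_S=s_S$. The function $u/s^k$ comes from $Q$ and restricts to $\lambda$. So it is algebraic over $\C(T)$, and hence lies in $\C(T)$. Thus $s$ has the required divisor.

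Now suppose that the geometric generic fibre of $S$ is connected. Then $\lambda\in\C(T)$, and we rescale $u$ so that $\lambda=1$. It remains to show that $k=1$.

Let $\tilde Z\to Z$ be the normalised cyclic cover defined by $\tilde s=u^{1/k}$. On generic fibres it is \'etale in codimension one by Step 2, and geometrically irreducible by the choice of $k$. By \eqref{int}, the corresponding cover of $\bar Z$ is \'etale near $S$. The preimage of $S$ is the disjoint union of $k$ copies of $S$, on which $\tilde s$ restricts to the forms $\zeta s_S$ with $\zeta^k=1$. By the Koll\'ar--Shokurov connectedness theorem, the non-klt locus of the geometric generic fibre of $\tilde Z$ has $k$ connected components.

Applying (F2) to a dlt model gives $k\le2$. If $k=2$, it also shows that $S$ has a single horizontal component $Y$, and gives a birational self-map of $Y$ taking $s_Y$ to $-s_Y$. This map is crepant as before, which contradicts (1). Hence $k=1$.

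\medskip
\emph{Step 4: $s_S$ extends to $\bar Z$.}
We have
\[
L-S\sim_\Q K_{\bar Z}+\{(n+1)\Delta\}+(n+1)\pi^*H .
\]
By Koll\'ar's theorems \cite[Theorem 6.3]{Fuj11}, $R^1\pi_*\mathcal O(L-S)$ is torsion free and $H^1(T,\pi_*\mathcal O(L-S))=0$. The image of $s_S$ in the first sheaf vanishes at the generic point. This is Step 3 if $S$ has a horizontal component, and is trivial otherwise. So the image is zero, and $s_S$ lifts to some $s\in H^0(\bar Z,L)$.

On $Z$ we have $\dv s\ge n\rd B+\rd{(n+1)\{B\}}$. Lemma \ref{arith}(1) gives $\dv s\ge nB$, that is, $s\in R_n(Z)$.

\medskip
\emph{Step 5: invariance.}
Let $Y$ be any lc place, with centre $C$. Every element of $R_n(Y)$ is the product of a form on $C$ with $(t_1\partial_{t_1}\wedge\dots\wedge t_k\partial_{t_k})^n$. So it is determined by its restriction to the stratum $C\times\{0\}^k$. For $s_Y$ this restriction is $s_C$, by induction. Since $s|_C=s_C$, formula \eqref{toric} gives $s|_Y=s_Y$.

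Thus the elements of $R_n(Z)$ satisfying (2) form a nonempty affine subspace. By (1) in lower dimension, it is preserved by $\Bir(Z,\Theta)$. By Lemma \ref{model}(4) we can average over a finite group, and obtain an invariant element $s_Z$.

\medskip
\emph{Step 6: singularities.}
Write $\frac1n\dv s_Z=B+f^*H'$ with $0\le H'\sim_\Q H$, and realise $W$ as a minimal stratum of $(Z,B)$. Since $s_Z|_W=s_W\ne0$, we have $f(W)\not\subset\Supp H'$.

Suppose that the lc threshold $t$ of $f^*H'$ for $(Z,B)$ is less than $1$. The pair $(Z,B+tf^*H')$ has an lc centre mapping into $\Supp H'$. On $W$ it induces the boundary $(1-t)B_W+\frac tn\dv s_W$, which is klt. So $W$ is still a minimal stratum on a dlt model that is an isomorphism at its generic point. As $(1-t)H$ is ample, (F3) gives $f(W)\subset\Supp H'$, a contradiction. This proves (3).
\end{proof}

\section{\bf Complements for Fano Type Varieties}\label{sec-ft}

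To construct admissible forms we need the following theorem. When $\cG$ consists of the multiples of a fixed number, it is due to Shokurov \cite{Sho} and Chen--Han--He--Xie \cite[Theorem 1.1]{CHHX}. We give a proof for all recurrent sets. Fix such a set $\cG$.

\begin{thm}\label{ft}
For all $d,p$ there is a nonempty finite set $\cN(d,p)\subset\cG\cap p\N$ with the following property. Suppose that
\begin{itemize}
\item $(X,\Theta+M)$ is projective generalised klt, of dimension at most $d$,
\item $\Theta$ is rational, $pM$ is b-Cartier and $K_X+\Theta+M\sim_\Q0$, and
\item $X$ is of Fano type.
\end{itemize}
Then for some $n\in\cN(d,p)$ there is a generalised lc pair $(X,\Theta^++M)$ with $n(K_X+\Theta^++M)\sim0$ and $n\Theta^+\ge\rd{(n+1)\Theta}$.
\end{thm}

We first prove three lemmas.

\begin{lem}\label{nonvan}
Fix $d,p$ and $\epsilon>0$. There is a finite subset of $\cG\cap p\N$ such that, for every $\Q$-factorial generalised $\epsilon$-lc pair as in Theorem \ref{ft}, the system $|-n(K_X+M)-\rd{(n+1)\Theta}|$ is nonempty for some $n$ in this subset.
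\end{lem}

\begin{proof}
\emph{Step 1.} We may assume that $\epsilon\le\frac12$. An MMP on $-K_X$ ends with an $\epsilon$-lc weak Fano variety. A general $\Q$-complement of it induces an $\epsilon$-lc Calabi--Yau structure on $X$ with big boundary. So $X$ lies in a bounded family \cite[Corollary 1.2]{Bir21}. The same holds for every model reached from $X$ by an MMP. This has three consequences.
\begin{enumerate}
\item[(a)] The rank of $\Cl(X)$ and the order of its torsion subgroup are bounded. Indeed $\Cl(X)$ embeds in $H^2(X_{\rm sm},\Z)$, and $X_{\rm sm}$ has finitely many topological types.
\item[(b)] There is a fixed $m$ with $|mD|\ne\emptyset$ for every pseudo-effective integral divisor $D$. To see this, run an MMP on $D$. Then use the boundedness of Cartier indices in bounded klt families \cite[Theorem 1.2]{HJ} and effective base point freeness \cite{Kol93}.
\item[(c)] There is a fixed $c_0$ such that an $\R$-divisor $D$ is pseudo-effective if and only if it is non-negative on every \emph{test curve}. By this we mean a curve $C\subset X_{\rm sm}$ in a covering family with $-K_X\cdot C\le c_0$.
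\end{enumerate}
For (c), suppose that $D$ is not pseudo-effective. Its MMP ends with a Mori fibre space whose general fibre is $\epsilon$-lc Fano, hence bounded. A general complete intersection curve of bounded degree in this fibre is a test curve on which $D$ is negative.

\medskip
\emph{Step 2.} Suppose that the lemma fails. Choose pairs $(X_i,\Theta_i+M_i)$ for which no $n\le i$ in $\cG\cap p\N$ works. Limits and ``almost all $i$'' will refer to a fixed non-principal ultrafilter. Write $\Theta_i=\sum_j\theta_{ij}D_{ij}$ with $\theta_{i1}\ge\theta_{i2}\ge\cdots$, and put $\theta_j=\lim_i\theta_{ij}$.

In the ultraproduct of the groups $\Cl(X_i)$, let $\Xi$ be the subgroup generated by $\kappa=[-p(K_{X_i}+M_i)]$ and the classes $\delta_j=[D_{ij}]$ with $\theta_j>0$. For a test curve $C_i$ we have $\Theta_i\cdot C_i\le c_0$. So each sequence of test curves defines a homomorphism $\gamma\colon\Xi\to\Z$, and on each generator the values of all such $\gamma$ are bounded.

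By (a) these homomorphisms span a space of finite dimension, so there are finitely many of them. Their common kernel consists of numerically trivial, hence torsion, classes, so it is finite. Thus $\Xi$ is finitely generated.

Let $\Xi^+$ be the monoid of classes that are effective for almost all $i$. The monoid $P=\{x\in\Xi\mid\gamma(x)\ge0\text{ for all }\gamma\}$ is finitely generated, and $mP\subset\Xi^+\subset P$ by (b) and (c). Since $\C[P]$ is a finite $\C[mP]$-module, $\Xi^+$ is finitely generated too. Let $\xi_1,\dots,\xi_h$ be nonzero generators. Each has $\sum_\gamma\gamma(\xi_l)\ge1$.

\medskip
\emph{Step 3.} Write $\delta_j=\sum_lm_{jl}\xi_l$ with $m_{jl}\in\Z_{\ge0}$. For each $\gamma$ we have $\sum_j\theta_j\gamma(\delta_j)\le\gamma(\kappa)/p$. So the series $\sum_j\theta_jm_{jl}$ converge, and $\theta_j\to0$. Choose $j_0$ such that $c_l=\sum_{j>j_0}\theta_jm_{jl}<1$ for all $l$. In $\Xi\otimes\R$ we can write
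\[
\frac\kappa p=\sum_{j\le j_0}\theta_j\delta_j+\sum_lc_l\xi_l+\sum_lr_l\xi_l,\qquad r_l\ge0 .
\]
Let $e$ be the order of the torsion subgroup of $\Xi$. By recurrence there is $n\in\cG\cap pe\N$ such that, for each of the finitely many coefficients $x$ on the right, $nx$ is as close as we like to a multiple $[nx]$ of $e$. Then in $\Xi$ we have
\[
\frac np\kappa=\sum_{j\le j_0}[n\theta_j]\delta_j+\sum_l([nc_l]+[nr_l])\xi_l ,
\]
because the difference of the two sides is $e$ times a torsion class. Since $\theta_j<1$ and $c_l<1$, we also have
\[
\rd{(n+1)\theta_j}\le[n\theta_j]\quad(j\le j_0),\qquad
\sum_{j>j_0}m_{jl}\rd{(n+1)\theta_j}\le\rd{(n+1)c_l}\le[nc_l].
\]
Hence $\frac np\kappa-\sum_j\rd{(n+1)\theta_j}\delta_j\in\Xi^+$. For almost all $i$ we have $\rd{(n+1)\theta_{ij}}\le\rd{(n+1)\theta_j}$ for every $j$, since only finitely many $j$ matter. So $n$ works for almost all $i$, a contradiction.
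\end{proof}

The next lemma is the lifting argument of \cite[Proposition 6.7]{Bir19}.

\begin{lem}\label{plt}
Let $(X,B+M)$ be projective, $\Q$-factorial and generalised plt, with $S=\rd B$ prime, $nM$ b-Cartier and $-(K_X+B+M)$ nef and big. If $(S,B_S+M_S)$ has an $n$-complement $B_S^+\ge B_S$, then $(X,B+M)$ has an $n$-complement.
\end{lem}

\begin{proof}
On a log resolution $\bar X$ to which $M$ descends, write the pullback of $K_X+B+M$ as $K_{\bar X}+\bar S+\Delta+M$. Put $L=-n(K_{\bar X}+\bar S+M)-\rd{(n+1)\Delta}$. The divisor $L-\bar S-K_{\bar X}-\{(n+1)\Delta\}$ is nef and big, so $H^1(L-\bar S)=0$.

Let $\bar B^+$ be the crepant pullback of $B_S^+$ to $\bar S$. Then $n\bar B^+-\rd{(n+1)\Delta}|_{\bar S}$ is a member of $|L|_{\bar S}|$. Lift it to $F\in|L|$, and let $B^+$ be the pushdown of $\bar S+\frac1n(F+\rd{(n+1)\Delta})$. Then $n(K_X+B^++M)\sim0$, and $B^+$ induces $B_S^+$ on $S$.

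For $t<1$, the boundary $(1-t)B+tB^+$ is generalised plt near $S$ by inversion of adjunction. It is then so everywhere, by the connectedness principle \cite[Lemma 2.14]{Bir19}. Letting $t\to1$ shows that $(X,B^++M)$ is generalised lc.
\end{proof}

\begin{lem}\label{base}
Assume Theorem \ref{ft} in dimension $d$. Let $(V,\Theta_V+M)$ satisfy its first two hypotheses, and suppose that $\Theta_V\ge H$ for an effective ample $\Q$-divisor $H$. Write $t(P)$ for the generalised log discrepancies. Then there are $n\in\cN(d,p)$ and a $\Q$-divisor $J\sim_\Q0$ such that
\begin{itemize}
\item $n(K_V+\Theta_V+J+M)\sim0$,
\item $\ord_PJ\le t(P)$ for all $P$, and
\item $-n\ord_PJ<t(P)$ if $t(P)<1$, or if $t(P)=1$ and $\ord_PH=0$.
\end{itemize}
\end{lem}

\begin{proof}
For small $\delta>0$, extract the finitely many exceptional $P$ with $t(P)+\delta\ord_PH\le1$. The crepant pullback of $\Theta_V-\delta H$ makes the new variety generalised klt weak log Fano, hence of Fano type. Apply Theorem \ref{ft} there, and let $J$ be the pushdown of $\Theta^+-\Theta$.
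\end{proof}

\subsection{Pulling back from a base}\label{pull}
We will use Lemma \ref{base} when the pair on $V$ is induced by adjunction from a surjective morphism $f\colon Z\to V$ and a Calabi--Yau structure on $Z$ with log discrepancies $a(E)$. Put $a^+(E)=a(E)-\ord_Ef^*J$.

If $E$ dominates $V$, then $a^+(E)=a(E)$. Otherwise $\ord_E$ restricts on $\C(V)$ to $m\ord_P$ for some divisor $P$ and some $m\in\N$, and $a(E)\ge mt(P)$. It follows that $a^+\ge0$, and that
\[
na^+(E)<(n+1)a(E)\quad\text{if $0<a(E)<1$, or if $a(E)=1$ and $\ord_Ef^*H=0$.}
\]

We also need effective adjunction for Fano type fibrations \cite[Theorem 1.5]{FM}; see also \cite[\S2]{Mor} and \cite[Proposition 6.3]{Bir19}. Given $d$ and $q$, there is a multiple $q'$ of $q$ with the following property. Let $(X,B+M)$ be projective generalised lc of dimension at most $d$, with $X$ of Fano type, $qB$ integral and $qM$ b-Cartier. Let $f\colon X\to T$ be a contraction with $K_X+B+M\sim_\Q0/T$. Then
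\begin{equation}\label{cbf}
q'(K_X+B+M)\sim q'f^*(K_T+B_T+M_T),
\end{equation}
where $B_T$ is the discriminant and $q'M_T$ is b-nef and b-Cartier. When $T$ is a point, this is \cite[Theorem 1.10]{Bir19}.

\begin{proof}[Proof of Theorem \ref{ft}]
We use induction on $d$, the case $d=0$ being trivial. We may assume that $X$ is $\Q$-factorial. Put
\[
q_0=p\prod_{n\in\cN(d-1,p)}(n+1),\qquad q_1=q_0\prod_{n\in\cN(d-1,q_0')}(n+1),
\]
where $q_0'$ is given by \eqref{cbf}. Put $B_i=\rd{q_i\Theta}/q_i$, so that $B_0\le B_1\le\Theta$. A \emph{completion} of $B_i$ is a $\Q$-divisor $\Theta'\ge B_i$ with $K_X+\Theta'+M\sim_\Q0$.

We will use the following consequence of the negativity lemma. If $X\dashrightarrow X'$ is an MMP on $-(K_X+B+M)$, then a completion of the transform of $B$ on $X'$ has crepant transform at least $B$ on $X$.

\medskip
\emph{Case 1: $\Theta-B_0$ is big, and some completion of $B_0$ is not generalised lc.}
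Run an MMP to make $-(K_X+B_0+M)$ nef and big. The resulting pair is generalised klt. Apply tie breaking to the given completion on a common log resolution $\bar X$. We obtain an snc sub-boundary $\Gamma$ such that $-(K_{\bar X}+\Gamma+M)$ is ample, exactly one component $S$ has coefficient $1$, and the pushdown of $\Gamma$ to $X$ is at least $B_0$.

Let $A'\sim_\Q-(K_{\bar X}+\Gamma+M)$ be general with very small coefficients. Let $X'\to X$ be a $\Q$-factorial model extracting only $S$, or the identity if $S$ lies on $X$. Let $\Theta'$ be the crepant transform of $\Gamma+A'$. Then $X'$ is of Fano type \cite[2.13]{Bir19}, and $(X',\Theta'+M)$ is generalised plt.

Adjunction gives a generalised klt Calabi--Yau pair on $S$. Let $S^t$ be a $\Q$-factorial model of it that extracts exactly the divisors of log discrepancy at most $1$. By the choice of $A'$, the boundary of $S^t$ contains the transform of $A'|_S$, and this transform is big. So $S^t$ is of Fano type. By induction it has an $n$-complement with $n\in\cN(d-1,p)$.

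Let $B'$ have coefficient $1$ along $S$ and agree with $\rd{(n+1)\Theta}/(n+1)$ elsewhere. Since $n+1$ divides $q_0$, the divisor $\Theta'-B'$ is effective. It is big and does not contain $S$. Its MMP ends with a generalised plt pair $(X'',B''+M)$ whose anti-log canonical divisor is nef and big.

Every prime divisor of $S''=\rd{B''}$ appears on $S^t$, so our complement pushes down to $S''$. Each coefficient $b$ of $B_{S''}$ has $1-b\in A$. This follows from the generalised form of \eqref{diff}, in which $M$ adds a multiple of $1/p$ to the sum \cite[proof of Lemma 3.3]{Bir19}. By Lemma \ref{arith}(1), the complement is at least $B_{S''}$.

Lemma \ref{plt} now gives an $n$-complement on $X''$. It is at least $B''$, because $(n+1)B''$ is integral. So it induces $\Theta^+\ge\rd{(n+1)\Theta}/(n+1)$ on $X$. As $n\Theta^+$ is integral, $n\Theta^+\ge\rd{(n+1)\Theta}$.

\medskip
\emph{Case 2: either $\Theta-B_0$ is not big, or every completion of $B_0$ is generalised lc and some completion of $B_1$ is not generalised klt.}
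In the first situation put $(X',\Theta')=(X,\Theta)$. In the second, let $(X',\Theta'+M)$ be a $\Q$-factorial generalised dlt model of that completion of $B_1$. Let $B'$ be the maximum of $\rd{\Theta'}$ and the transform of $B_0$. An MMP on $\Theta'-B'$ ends with a contraction $f\colon X''\to T$ such that $\Theta''=B''+f^*H$, where $H$ is effective and ample. The boundaries $\Theta''$ and $B''$ have the same lc places.

We claim that all these places dominate $T$, and that $\dim T<\dim X$. In the first situation this is clear. In the second, suppose that some place does not dominate $T$. An effective divisor $H_1\sim_\Q H$ containing its image then gives a completion of $B_0$ that is not generalised lc. This is impossible. Since there is at least one lc place, $f$ is not birational either.

Apply \eqref{cbf} to $B''$. The pair $(T,B_T+H+M_T)$ is generalised klt, so Lemma \ref{base} applies with $n\in\cN(d-1,q_0')$. A prime divisor of $X'$ outside $\Supp\Theta'$ is not contracted and is not contained in $f^*H$. By \ref{pull}, $\Theta''+f^*J$ induces an $n$-complement of $(X',\Theta'+M)$. Its pushdown to $X$ works, since $\rd{(n+1)B_1}=\rd{(n+1)\Theta}$.

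\medskip
\emph{Case 3: every completion of $B_1$ is generalised klt.}
Then $(X,B_1+M)$ is exceptional. By \cite[Lemma 7.2]{Bir19}, all its completions are generalised $\epsilon$-lc for some $\epsilon=\epsilon(d,q_1)>0$. Lemma \ref{nonvan}, with $q_1$ in place of $p$, gives $n$ in a fixed finite subset of $\cG\cap q_1\N$ and a divisor
\[
F\in|-n(K_X+M)-\rd{(n+1)\Theta}| .
\]
Then $\Theta^+=\frac1n(F+\rd{(n+1)\Theta})$ is a completion of $B_1$. So it is generalised klt, and it is the required complement.
\end{proof}

\section{\bf Invariant Complements for Klt Calabi--Yau Pairs}

\begin{thm}\label{klt}
Let $c\ge0$ and let $\cG$ be recurrent. There is a finite set $\cN\subset\cG$ of even numbers such that every klt CY pair $(W,\Theta)$ of dimension at most $c$ carries an admissible $n$-form for some $n\in\cN$.
\end{thm}

\begin{proof}
\emph{Step 1: an invariant form.}
Apply Lemma \ref{model} with $\rho=1$ on $(0,1]$. We may then assume that $\Theta=f^*H$ for a contraction $f\colon W\to T$, and that $\ord_Ef^*H=0$ whenever $a(E)=1$. The group $\Bir(W,\Theta)$ acts on $T$ through a finite group $G$ preserving $H$. Put $V=T/G$.

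The geometric generic fibre $F$ of $f$ is klt with $K_F\sim_\Q0$. By Theorem \ref{index}(1) and (2), there is an even $p=p(c)$ such that $pK_F\sim0$ and $\Bir(F,0)$ acts trivially on $H^0(pK_F)$. So the $p$-forms on $W$ with vertical divisor span a line over $\C(T)$, on which $G$ acts semilinearly. By Hilbert's Theorem 90, there is such a form $s_0$ invariant under $\Bir(W,\Theta)$. If $T$ is a point, every power of $s_0$ is admissible. So assume that $\dim T>0$.

\medskip
\emph{Step 2: a generalised pair on $V$.}
The divisor $\frac1p\dv s_0-\Theta$ is vertical, invariant and $\Q$-principal. Hence it is the pullback of a $\Q$-principal divisor $L$ on $V$. For a divisor $P$ over $T$ or over $V$, put
\[
t(P)=\inf_E\frac{a(E)}{m_E},\qquad t_0(P)=\inf_E\frac{a_{s_0}(E)}{m_E}=t(P)-\ord_PL ,
\]
where $E$ runs over the divisors whose valuation restricts to $m_E\ord_P$. Define b-divisors $\Theta_V$ and $M$ over $V$, with coefficients $1-t(P)$ and $t_0(P)-1-\ord_PK_V$ respectively. Then
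\[
K_V+\Theta_V+M=-L .
\]
The same formulas over $T$ define the discriminant and the moduli b-divisor $M_T$ of $f$.

Let $P'$ be a divisor over $T$ lying above $P$, with ramification index $e$. All divisors above $P$ are conjugate, so $t_0(P')=et_0(P)$. By the Hurwitz formula, $M_T$ is the pullback of $M$. Now $M_T$ descends to a nef divisor on some model \cite[Theorem 0.2]{Amb04}, which we may take $G$-equivariant. So $M$ descends to a nef divisor on the quotient of that model.

Thus $(V,\Theta_V+M)$ is generalised klt, with log discrepancies $t(P)$. Let $H_V$ be the ample divisor that pulls back to $H$. Then $\Theta_V-H_V$ is the discriminant of $(W,0)$, so $\Theta_V\ge H_V$.

\medskip
\emph{Step 3: the denominators of $M$ are bounded.}
By Theorem \ref{index}(3), there is a multiple $p'=p'(c)$ of $p$ such that $k=p't_0(P')$ is an integer. We claim that $e$ divides $k\ell$, where $\ell=\ell(c,p')$.

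Take an equivariant model of $T$ on which $P'$ is a divisor. Choose $g\in\Bir(W,\Theta)$ lifting a generator of the inertia group of $P'$. Cut the quotient model by $\dim T-1$ general very ample divisors, and take preimages. Multiply $s_0$ by the $p$-th powers of their local equations, which are invariant, and restrict it. By Bertini's theorem this changes neither $e$ nor $t_0(P')$.

So we may assume that $T$ is a smooth curve, that $P'$ is a point $o$, and that $g$ fixes $s_0$. The map $g$ acts on the cotangent space at $o$ by a primitive $e$-th root of unity $\zeta$. We work over a small invariant neighbourhood of $o$.

Take a log resolution, with boundary the reduced fibre over $o$ plus the horizontal exceptional divisors, and run an MMP over $T$. By Theorem \ref{gmm}, it ends with a dlt pair $(Y,\Delta)$ such that $K_Y+\Delta\sim_\Q0$. Since $F$ is klt, the horizontal exceptional divisors are contracted, and $\Delta$ is the reduced fibre.

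Let $u$ be a uniformiser at $o$, and put $s_1=s_0^{p'/p}u^k$. The divisor $\dv s_1-p'\Delta$ is a multiple of the fibre. By the choice of $k$, the infimum of $a_{s_1}(E)/m_E$ over $o$ is zero, so $\dv s_1=p'\Delta$.

Now $g^*s_1/s_1$ is a unit on $T$ with value $\zeta^k$ at $o$. In particular $g$ is crepant for $(Y,\Delta)$. Let $W_0$ be a minimal stratum in the fibre. By (F1), some crepant birational self-map of $W_0$ multiplies $s_1|_{W_0}$ by $\zeta^k$. Theorem \ref{index}(2) gives $\zeta^{k\ell}=1$, which proves the claim.

Hence $t_0(P)=k/(p'e)\in\frac1{p'\ell}\Z$ for every $P$. So $p'\ell M$ is integral on every model, and is therefore b-Cartier.

\medskip
\emph{Step 4: conclusion.}
Put $\cN=\cN(c,p'\ell)$. Take $n$ and $J$ from Lemma \ref{base}. We have $n(J-L)=\dv h$ for some $h\in\C(V)$. The $n$-form $s=s_0^{n/p}h$ is invariant, and $\frac1n\dv s-\Theta$ is the pullback of $J$. By \ref{pull} and Step 1, $s$ is admissible.
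\end{proof}

\section{\bf Log Fano Pairs without Small Complements}

Pairs with unbounded complements were first found by Shokurov \cite{Sho}. We need log Fano examples with prescribed coefficients.

\begin{prop}\label{ex1}
Let $1=\sum_j\beta_{ej}$, for $e=1,\dots,k$, be finitely many sums with terms in $(0,1)$. There is a projective lc log Fano threefold $(X,B)$, with coefficients $1$ and the $\beta_{ej}$, with the following property. If all terms of one of the sums lie in $\frac1{n+1}\Z$, then $(X,B)$ has no $n$-complement.
\end{prop}

\begin{proof}
Let $F$ be a smooth projective toric surface with distinct torus fixed points $x_1,\dots,x_k$, embedded by a sufficiently ample complete linear system. Let $X_0$ be the projective cone over $F$, with hyperplane class $H$. Let $S$ be the cone over the toric boundary. Then $(X_0,S)$ is lc and $K_{X_0}+S\sim-H$. The ruling $C_e$ over $x_e$ is an lc centre.

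Blow up distinct points $p_{ej}\in C_e$ other than the vertex. Call the result $Y$, with exceptional divisors $E_{ej}$. Then $K_Y+S_Y\sim-H$. The boundary $B_Y=S_Y+\sum\beta_{ej}E_{ej}$ is lc. For each choice $\mathbf j=(j(e))_e$, put $H_{\mathbf j}=H-\sum_eE_{e,j(e)}$. We have
\[
-(K_Y+B_Y)\sim_\R\sum_{\mathbf j}\Big(\prod_e\beta_{e,j(e)}\Big)H_{\mathbf j}.
\]
The hyperplanes containing all the $C_e$ cut out their union scheme-theoretically away from the vertex. Some hyperplane through the points $p_{e,j(e)}$ misses the vertex. So each $H_{\mathbf j}$ is free.

The hyperplanes of the first kind also embed $F\setminus\{x_1,\dots,x_k\}$. Hence the only curves on which all $H_{\mathbf j}$ are trivial are the transforms of the $C_e$. The ample model $Y\to X$ of $-(K_Y+B_Y)$ is therefore small, and $(X,B)$ is lc log Fano.

An $n$-complement on $X$ gives one on $Y$, say $B^+$. The effective divisor $B^+-S_Y\sim_\Q H$ cannot contain the lc centre $C_e$. Therefore
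\[
1=H\cdot C_e\ge\frac1n\sum_j\rd{(n+1)\beta_{ej}} .
\]
If all $(n+1)\beta_{ej}$ are integers, the right side is $\frac{n+1}n$, which is absurd.
\end{proof}

\begin{prop}\label{ex2}
Let $x$ be irrational, $m\ge2$ and $N\in\N$. There is a klt log Fano pair on $\PP^{2m-2}$ with irrational coefficients such that, if it has an $n$-complement with $n\le N$, then $m\mid n$ and $\|nx\|<1/m$.
\end{prop}

\begin{proof}
Put $\alpha=\{mx\}/m$ and $\alpha'=\frac1m-\alpha$. Take $m$ general hyperplanes with coefficient $1-\alpha$, and $m$ with coefficient $1-\alpha'$. The total degree is $2m-1$. Lower all coefficients by a rational number so small that no $\rd{(n+1)b}$ with $n\le N$ changes.

If there is an $n$-complement with $n\le N$, comparing degrees gives
\[
m\big(\{(n+1)\alpha\}+\{(n+1)\alpha'\}\big)\le1 .
\]
The left side is a positive integer congruent to $n+1$ modulo $m$. So $m\mid n$. Both $\alpha$ and $\{(n+1)\alpha\}$ lie in $(0,\frac1m)$, and $x-\alpha\in\frac1m\Z$. Hence $\|nx\|=\|n\alpha\|<\frac1m$.
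\end{proof}

\section{\bf Complements for Slc Pairs}

\begin{proof}[Proof of Theorems \ref{main} and \ref{zero}]
Let $\cN$ be given by Theorem \ref{klt}. For Theorem \ref{zero}, take instead $\cN=\{n\}$ with $n$ any even number: on a point, the constant $1$ is an admissible $n$-form.

\medskip
\emph{Step 1.} Let $\Theta$ be the given $\R$-complement, and let $\bigsqcup(X_i,\Theta_i)$ be the normalisation of $(X,\Theta)$. The different on the normalised conductor is invariant under the gluing involution $\tau$ \cite[5.12]{Kol}.

Choose a rational boundary $\Theta'$ close to $\Theta$, in the smallest rational affine space of divisors containing $\Theta$. Rational coefficients are unchanged. We may assume that $\lceil(n+1)\Theta'\rceil=\lceil(n+1)\Theta\rceil$ for all $n\in\cN$. The $\R$-linear triviality of $K_{X_i}+\Theta_i$, the invariance of the different, and the vanishing of a log discrepancy are rational affine conditions. So the $(X_i,\Theta_i')$ are CY pairs with the same lc places as before, and $\tau$ is crepant for them.

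As $X$ is connected and $S_2$, it is connected in codimension one. Hence all $(X_i,\Theta_i')$ have the same source $W$, and $\dim W\le c$. Choose $n\in\cN$ and an admissible $n$-form on $W$.

Let $\Lambda_0$ be the set of coefficients of $B$ in $(0,1)\cap\frac1{n+1}\Z$. Put $\Lambda=\Lambda_0$ if $1\notin\langle\Lambda_0\rangle$, and $\Lambda=\emptyset$ otherwise.

\medskip
\emph{Step 2.} Theorem \ref{ext} gives $n$-forms $s_i\in R_n(X_i)$. The divisors $\frac1n\dv s_i$ are lc boundaries, with coefficient $1$ along the conductor. By parts (1) and (2) of that theorem, the restrictions of the $s_i$ to the conductor are $\tau$-invariant.

Let $B^+$ be the divisor on $X$ obtained from $\sum\frac1n\dv s_i$ by removing the conductor. Since $n$ is even, the inverses $s_i^{-1}$ descend to a generator of $\omega_X^{[n]}(nB^+)$ in codimension one \cite[5.8]{Kol}. As $X$ is $S_2$, we get $n(K_X+B^+)\sim0$. The pair $(X,B^+)$ is slc because its normalisation is lc.

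\medskip
\emph{Step 3.} Let $b,\theta,\theta',b^+$ be the coefficients of a prime divisor in $B,\Theta,\Theta',B^+$. Put $a=1-\theta'$ and $a^+=1-b^+$, so that $a^+\le\rho(a)$.

If $a\in A(\Lambda)$, then $a^+\le a$. Otherwise put $k=\rd{(n+1)a}$. By \eqref{rho} we have $a^+\le\frac{k+1}{n+1}$, so the integer $na^+$ is at most $k$. In both cases $na^+\le(n+1)a$. Therefore
\[
nb^+\ge\lceil(n+1)\theta'\rceil-1\ge(n+1)\theta-1\ge(n+1)b-1 ,
\]
and $B^+$ is a weak $n$-complement.

Finally, suppose that $1\notin\langle\Lambda_0\rangle$ and that equality holds throughout with $b<1$. Then $b=\theta=\theta'\in\Lambda\cup\{0\}$, so $a\in A(\Lambda)$. This gives $nb^+\ge nb>(n+1)b-1$, a contradiction. So $B^+$ is an $n$-complement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hyper}]
There are only finitely many ways to write $1$ as a sum of positive elements of a DCC set. Let $I$ be a common denominator for $\mathfrak R$ and for all terms of such sums in $\Phi(\mathfrak R)$. If $I\mid n$, none of these terms lies in $(0,1)\cap\frac1{n+1}\Z$. So Theorem \ref{main} with $\cG=I\N$ gives an $n$-complement $B^+$ with $n\in\cN$.

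Each coefficient $b$ of $B$ has $1-b\in A$, so $B^+\ge B$ by Lemma \ref{arith}(1). Such a complement is also an $n'$-complement for every multiple $n'$ of $n$. Hence the least common multiple of $\cN$ works for all pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Theorem \ref{main} with $\cG=\cG(\Lambda)$ shows that (1) implies (2). Clearly (2) implies (3).

Suppose that (1) fails. Then there are $x_1,\dots,x_k$ and $\delta>0$ such that no $n\in\cG(\Lambda)$ has $\|nx_i\|<\delta$ for all $i$. We may assume that some $x_i$ is irrational. Fix an integer $m>\max(1,1/\delta)$ divisible by the denominators of the rational $x_i$.

Let $N\in\N$. For each $n\le N$ outside $\cG(\Lambda)$, write $1$ as a sum of elements of $\Lambda\cap\frac1{n+1}\Z$. Take the threefold of Proposition \ref{ex1} for these sums. Form its product with the pairs of Proposition \ref{ex2}, one for each irrational $x_i$. This is an lc log Fano pair with coefficients of the allowed kind, and its dimension does not depend on $N$.

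An $n$-complement of the product restricts to an $n$-complement on a general copy of each factor. If $n\le N$, the threefold forces $n\in\cG(\Lambda)$, while the other factors force $\|nx_i\|<\delta$ for all $i$. This is impossible, so (3) fails.
\end{proof}

It remains to check the examples given after Theorem \ref{class}. If $\Lambda$ satisfies the DCC, then $\cG(\Lambda)\supset I\N$ for some $I$, as in the proof of Corollary \ref{hyper}. If $\Lambda\subset[\frac12,1)$, the only possible sum is $\frac12+\frac12$, so $\cG(\Lambda)\supset2\N$. If $\Lambda=[\delta,1)\cap\Q$ with $\delta<\frac12$, then splitting $n+1$ into two nearly equal parts shows that $\cG(\Lambda)$ is finite, hence not recurrent.

\begin{thebibliography}{99}

\bibitem{Amb03} F. Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. \textbf{240} (2003), 214--233.

\bibitem{Amb04} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004), 229--255.

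\bibitem{Bir12} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES \textbf{115} (2012), 325--368.

\bibitem{Bir19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019), 345--463.

\bibitem{Bir21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem{BZ} C. Birkar and D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES \textbf{123} (2016), 283--331.

\bibitem{CHHX} G. Chen, J. Han, Y. He and L. Xie, \emph{Boundedness of complements for generalized pairs}, arXiv:2501.03739.

\bibitem{CHX} G. Chen, J. Han and Q. Xue, \emph{Boundedness of complements for log Calabi--Yau threefolds}, arXiv:2409.01310.

\bibitem{FFMP} F. Figueroa, S. Filipazzi, J. Moraga and J. Peng, \emph{Complements and coregularity of Fano varieties}, Forum Math. Sigma \textbf{13} (2025), e39.

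\bibitem{FMM} S. Filipazzi, M. Mauri and J. Moraga, \emph{Index of coregularity zero log Calabi--Yau pairs}, Algebra Number Theory \textbf{19} (2025), no. 2.

\bibitem{FM} S. Filipazzi and J. Moraga, \emph{Strong $(\delta,n)$-complements for semi-stable morphisms}, arXiv:1810.01990.

\bibitem{FMX} S. Filipazzi, J. Moraga and Y. Xu, \emph{Log canonical $3$-fold complements}, arXiv:1909.10098.

\bibitem{Fuj00} O. Fujino, \emph{Abundance theorem for semi log canonical threefolds}, Duke Math. J. \textbf{102} (2000), 513--532.

\bibitem{Fuj11} O. Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 727--789.

\bibitem{FG} O. Fujino and Y. Gongyo, \emph{Log pluricanonical representations and the abundance conjecture}, Compos. Math. \textbf{150} (2014), 593--620.

\bibitem{HJ} J. Han and C. Jiang, \emph{Total Cartier index of a bounded family}, arXiv:2503.23968.

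\bibitem{HJL} Z. Hu, Y. Ji and K. Liu, \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116.

\bibitem{HLS} Z. Hu, K. Liu and Y. Shen, \emph{Uniform indices and effective Iitaka fibrations}, arXiv:2612.25064.

\bibitem{Kol93} J. Koll\'ar, \emph{Effective base point freeness}, Math. Ann. \textbf{296} (1993), 595--605.

\bibitem{Kol} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. \textbf{200}, Cambridge Univ. Press, 2013.

\bibitem{KolS} J. Koll\'ar, \emph{Sources of log canonical centers}, in Minimal models and extremal rays (Kyoto, 2011), Adv. Stud. Pure Math. \textbf{70} (2016), 29--48.

\bibitem{Liu} Liu, \emph{Boundedness of complements for log canonical pairs}, preprint, liuxiv:2610.0004v3 (2026), as cited in \cite{HLS}.

\bibitem{Mor} J. Moraga, \emph{On a toroidalization for klt singularities}, arXiv:2106.15019.

\bibitem{OA1} OpenAI, \emph{Log abundance in characteristic zero}, preprint (2026), github.com/openai/math.

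\bibitem{OA2} OpenAI, \emph{Uniform indices for semi-log-canonical log Calabi--Yau pairs}, preprint (2026), github.com/openai/math.

\bibitem{OA3} OpenAI, \emph{Uniform log Iitaka fibrations and bounded moduli denominators}, preprint (2026).

\bibitem{Sho} V. V. Shokurov, \emph{Existence and boundedness of $n$-complements}, arXiv:2012.06495.

\bibitem{Xu} Y. Xu, \emph{Complements on log canonical Fano varieties}, arXiv:1901.03891.

\end{thebibliography}
\end{document}
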